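\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\modu}{mod}
\DeclareMathOperator{\thick}{thick}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\ann}{ann}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\tr}{tr}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}\newcommand{\g}{\mathfrak g}

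\begin{document}

\title[Three terms versus four]{The rank and boundedness problems in tilting theory: three terms versus four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Lambda$ be an Artin algebra with $n$ simple modules. We prove that a three-term presilting complex has at most $n$ non-isomorphic indecomposable summands, and that it is silting when it has $n$. This answers the rank question of Rickard and Schofield affirmatively in projective dimension two.

For four terms both statements fail, and there is no bound at all. We construct an algebra of finite global dimension with infinitely many indecomposable modules of projective dimension three and no extensions of positive degree between or within them. So Happel's boundedness conjecture fails in finite global dimension.

We also prove the three conjectures of Mart\'inez and Mendoza on $\tau_n$-tilting modules.
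\end{abstract}
\maketitle

\section{Introduction}

Let $\Lambda$ be an Artin algebra. All modules are finitely generated. For a module or complex $X$, let $|X|$ be the number of isomorphism classes of its indecomposable summands. Thus $|\Lambda|$ is the number of simple modules.

A complex $X\in K^b(\proj\Lambda)$ is \emph{presilting} if $\Hom(X,X[i])=0$ for $i>0$. It is \emph{silting} if moreover $\thick X=K^b(\proj\Lambda)$. It is \emph{$(d+1)$-term} if it is concentrated in degrees $-d,\dots,0$.

A module $T$ is \emph{pretilting} if $\pd T<\infty$ and $\Ext^{>0}(T,T)=0$. It is \emph{$d$-tilting} if moreover $\pd T\le d$ and there is an exact sequence $0\to\Lambda\to T^0\to\dots\to T^d\to0$ with $T^i\in\add T$. A module is tilting exactly when its minimal projective resolution is silting \cite[Corollary 3.7]{We}.

The classes of the non-isomorphic indecomposable summands of a silting complex form a basis of $K_0(\proj\Lambda)$ \cite[Theorem 2.27]{AI}. This leads to two basic questions about a presilting complex $X$.
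\begin{itemize}
\item \textbf{Boundedness.} Is $|X|\le|\Lambda|$?
\item \textbf{Rank.} If $|X|=|\Lambda|$, is $X$ silting?
\end{itemize}
For modules, the rank question was asked by Rickard and Schofield \cite{RS}. The inequality $|T|\le|\Lambda|$ for modules with $\Ext^{>0}(T,T)=0$ is known as Happel's boundedness conjecture; see \cite{Ha} and \cite[\S5]{En}.

These questions decide how much of $\tau$-tilting theory survives in higher degrees. Let $P_{\ge-n}(M)$ be the part of the minimal projective resolution of $M$ in degrees $-n,\dots,0$. Mart\'inez and Mendoza \cite{MM} introduced \emph{$\tau_n$-rigid} modules and showed that they are the modules $M$ for which $P_{\ge-n}(M)$ is presilting \cite[Theorem 3.4]{MM}. They call $M$ \emph{$\tau_n$-tilting} if this complex is silting. For $n=1$ this can be tested by counting summands \cite{AIR}. For $n\ge2$ no such test was known. The same difficulty is pointed out in \cite{AHJ,CW,RV}.

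\subsection*{What was known}
For two-term complexes both answers are positive, because every presilting complex can then be completed to a silting complex \cite{Bo,AIR}. Completion fails already in projective dimension two \cite{RS}; see also \cite{LZ}. Beyond two terms, positive results required special algebras, such as representation-finite algebras \cite{RS,En} or gentle algebras (see \cite{APS} and \cite[\S1]{CT}).

With no restriction on the number of terms, the rank question has a negative answer. Kalck \cite{Ka} deduced this for complexes from Krah's phantom category on a rational surface \cite{Kr}. Chang and Tang \cite{CT} transferred the example to pretilting modules over a quasi-hereditary $\mathbb C$-algebra. They also found a pretilting module with $|\Lambda|-1$ summands and no completion. None of these examples has more than $|\Lambda|$ summands.

The recent counterexample to the Auslander--Reiten conjecture \cite{OAI} gives a self-orthogonal module with more than $|\Lambda|$ summands, but its projective dimension is necessarily infinite. To our knowledge, boundedness was open for presilting complexes, for pretilting modules and for algebras of finite global dimension, and the rank question was open in projective dimension two.

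\subsection*{Results}
We answer both questions for every number of terms.

\begin{main}\label{A}
Let $\Lambda$ be an Artin algebra and $X$ a three-term presilting complex. The classes of the non-isomorphic indecomposable summands of $X$ are linearly independent in $K_0(\proj\Lambda)$. In particular $|X|\le|\Lambda|$. Equality holds if and only if $X$ is silting.
\end{main}

\begin{cor}\label{cor}
Let $\Lambda$ be an Artin algebra.
\begin{enumerate}
\item A module $T$ with $\pd T\le2$ and $\Ext^1(T,T)=\Ext^2(T,T)=0$ satisfies $|T|\le|\Lambda|$, with equality if and only if $T$ is tilting.
\item If $M$ is $\tau_2$-rigid, $P$ is projective and $\Hom(P,M)=0$, then $|M|+|P|\le|\Lambda|$. A module $M$ is $\tau_2$-tilting if and only if it is $\tau_2$-rigid and $|M|=|\Lambda|$.
\end{enumerate}
\end{cor}

\begin{main}\label{B}
Let $k$ be a field.
\begin{enumerate}
\item If $\operatorname{char}k=0$, there are a $91$-dimensional $k$-algebra $\Lambda$ with four simple modules and pairwise non-isomorphic indecomposable modules $T_1,T_2,T_3,\dots$ of projective dimension three such that
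\[
\Ext^i_\Lambda(T_m,T_n)=0\qquad\text{for all }i,m,n\ge1 .
\]
Moreover $[T_n]=n[T_1]$ in $K_0(\proj\Lambda)$.
\item For arbitrary $k$ and every $r\ge1$, there is a finite-dimensional $k$-algebra $\Lambda$ with four simple modules and pairwise non-isomorphic indecomposable modules $T_1,\dots,T_r$ of projective dimension three with the same $\Ext$-vanishing. They all have the same class in $K_0(\proj\Lambda)$.
\item In both cases such modules also exist over a finite-dimensional $k$-algebra of finite global dimension with eight simple modules.
\end{enumerate}
\end{main}

For $s\ge2$, the pretilting module $T_1\oplus\dots\oplus T_s$ is not a summand of any silting complex, because the classes of its summands are dependent. Taking $s=|\Lambda|$ answers the rank question negatively over every field, in the least possible projective dimension, without using phantoms. These modules are $\tau_n$-rigid for all $n\ge3$. So the $\tau_n$-tilting modules can be recognized by counting, over all algebras, exactly when $n\le2$.

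\begin{center}
\begin{tabular}{l|ccc}
 & two terms & three terms & four or more terms\\ \hline
Boundedness & yes \cite{AIR} & yes (Theorem \ref{A}) & no (Theorem \ref{B})\\
Rank & yes \cite{AIR} & yes (Theorem \ref{A}) & no (Theorem \ref{B})
\end{tabular}
\end{center}

For general $n$, the following criterion replaces counting.

\begin{main}\label{C}
Let $n\ge1$. A $\Lambda$-module $M$ is $\tau_n$-tilting if and only if it is $\tau_n$-rigid, sincere, and $n$-tilting over $\Lambda/\ann M$. Consequently Conjectures 1, 2 and 3 of \cite[\S7]{MM} are true.
\end{main}

The ``if'' direction was proved for $n\le2$ in \cite[Theorem 6.10]{MM}, and the case $n=1$ is part of $\tau$-tilting theory. The three proofs are independent of each other.

\section{Three terms: proof of Theorem \ref{A}}

The plan is to tilt the standard t-structure twice, so that $\Hom(X,-)$ becomes exact on the heart. This gives linear independence. When $|X|=|\Lambda|$ we show that the new heart has finite length, and this forces $X$ to generate.

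Let $\Lambda$ be an Artin algebra over the commutative artinian ring $R$, and let $\ell$ denote length over $R$. Put $\cD=D^b(\modu\Lambda)$. Its morphism groups have finite length.

By a \emph{heart} we mean the heart $\cA$ of a bounded t-structure on $\cD$. We write $H^i_\cA$ for its cohomology functors and $H^i$ for ordinary cohomology. Short exact sequences in $\cA$ are the triangles with all three terms in $\cA$, and $K_0(\cA)=K_0(\cD)$.

We use the tilting construction of Happel, Reiten and Smal\o{} \cite{HRS}. If $(\cT,\cF)$ is a torsion pair in a heart $\cA$, then
\[
\{Y\in\cD: H^{-1}_\cA Y\in\cF,\ H^0_\cA Y\in\cT,\ H^i_\cA Y=0\text{ for }i\ne-1,0\}
\]
is again a heart, called the \emph{tilt} of $\cA$. Each of its objects sits in a short exact sequence $0\to(H^{-1}_\cA Y)[1]\to Y\to H^0_\cA Y\to0$ in the tilt.

Let $X=X_1\oplus\dots\oplus X_r$ be three-term presilting. We may assume that the $X_i$ are indecomposable and pairwise non-isomorphic. Put $F^iY=\Hom_\cD(X,Y[i])$ and $F=F^0$.

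\subsection{Two tilts}

\begin{lem}\label{amp}
Let $\cA$ be a heart and $a\ge0$. Suppose that $F^i\cA=0$ for $i\notin[0,a]$, and put $N=H^0_\cA X$. Then $H^j_\cA X=0$ for $j>0$. The canonical map $X\to N$ induces isomorphisms $\Hom(N,-)\cong F$ on $\cA$ and $F^aX\cong F^aN$. The functor $F^a$ is right exact on $\cA$.
\end{lem}

\begin{proof}
If $j$ is maximal with $H^j_\cA X\ne0$, there is a nonzero map $X\to(H^j_\cA X)[-j]$. Hence $j\le0$. So there is a triangle $X'\to X\to N\to X'[1]$ in which $X'$ is an iterated extension of objects of $\cA[j]$ with $j\ge1$. This gives $\Hom(N,-)\cong F$ on $\cA$. It also gives $F^iX'=0$ for $i\ge a$, so $F^aX\cong F^aN$. Right exactness follows from $F^{a+1}\cA=0$.
\end{proof}

\begin{pro}\label{hearts}
There are a tilt $\cB$ of $\modu\Lambda$ and a tilt $\cH$ of $\cB$ such that:
\begin{enumerate}
\item $F^i\cH=0$ for $i\ne0$, so that $F$ is exact on $\cH$;
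\item the Serre subcategory $\cW=\{Y\in\cH:FY=0\}$ is contained in $\cB[1]$.
\end{enumerate}
\end{pro}

\begin{proof}
Lemma \ref{amp} applies to $\modu\Lambda$ with $a=2$. So $\cT=\{M:F^2M=0\}$ is closed under quotients and extensions, and it contains $H^0X$ because $F^2X=0$. Since modules have finite length, $\cT$ is the torsion class of a torsion pair $(\cT,\cF)$. We have $F\cF=\Hom(H^0X,\cF)=0$. Hence the tilt $\cB$ satisfies $F^i\cB=0$ for $i\ne0,1$.

Now apply the lemma to $\cB$ with $a=1$, and let $N=H^0_\cB X$. Let $\cT'$ consist of the quotients in $\cB$ of the objects $N^m$, and let $\cF'=\{Y\in\cB:FY=0\}$. Then $F^1\cT'=0$ and $\Hom(\cT',\cF')=0$.

Given $Y\in\cB$, choose finitely many generators of the $R$-module $\Hom(N,Y)$. Let $Y'\in\cT'$ be the image of the resulting map $N^m\to Y$. Then $FY'\to FY$ is onto and $F^1Y'=0$, so $Y/Y'\in\cF'$. Thus $(\cT',\cF')$ is a torsion pair. Its tilt $\cH$ satisfies (1).

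If $Y\in\cW$, then its quotient $H^0_\cB Y$ is killed by $F$. This quotient lies in $\cT'\cap\cF'=0$, which proves (2).
\end{proof}

Put $P=H^0_\cH X$. By Lemma \ref{amp} with $a=0$, we have $F=\Hom(P,-)$ on $\cH$ and $\End(P)\cong\End(X)$. So $F$ identifies $\add P$ with the finitely generated projective right $\End(X)$-modules. Since $F$ is exact, taking cokernels shows that every finitely generated right $\End(X)$-module has the form $FL$ with $L\in\cH$.

Choose $L_j\in\cH$ such that $FL_j$ is the simple module belonging to $X_j$. Consider the Euler pairing
\[
\chi:K_0(\proj\Lambda)\times K_0(\cD)\to\mathbb Z,\qquad
\chi(Z,Y)=\sum_i(-1)^i\ell\bigl(\Hom(Z,Y[i])\bigr).
\]
Then $\chi(X_i,L_j)=\ell(\Hom(X_i,L_j))$, which is nonzero exactly when $i=j$. Hence $[X_1],\dots,[X_r]$ are linearly independent and $r\le|\Lambda|$.

If $X$ is silting, then $r=|\Lambda|$ by \cite[Theorem 2.27]{AI}. It remains to prove the converse.

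\subsection{A chain condition}
A tilt of $\modu\Lambda$ need not be noetherian or artinian. The following lemma, in the spirit of the Fitting and Harada--Sai lemmas, is a substitute.

\begin{lem}\label{chain}
Let $\cB$ be the tilt of $\modu\Lambda$ at a torsion pair $(\cT,\cF)$. Let $K_0,K_1,\ldots\in\cB$ satisfy $\ell(H^{-1}K_i)=\ell(H^0K_i)$ for all $i$. Then there is no infinite sequence of non-invertible monomorphisms $\cdots\to K_1\to K_0$ in $\cB$, and no infinite sequence of non-invertible epimorphisms $K_0\to K_1\to\cdots$.
\end{lem}

\begin{proof}
We use the following observation. If $M'\xrightarrow{u}M\xrightarrow{v}M''$ are module maps and the images of $u$, $v$ and $vu$ have the same length, then
\begin{equation}\label{fit}
M=\im u\oplus\ker v .
\end{equation}
Indeed, the two submodules intersect trivially and their lengths add up to $\ell(M)$.

Suppose we have a sequence of non-invertible monomorphisms. The maps $H^{-1}K_{i+1}\to H^{-1}K_i$ are injective. After discarding finitely many terms they are bijective, and then all $H^0K_i$ have the same length.

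Colour each pair $i<j$ by the length of the image of $H^0K_j\to H^0K_i$. There are finitely many colours. By Ramsey's theorem there are $i<j<l$ whose three pairs have the same colour. So \eqref{fit} applies to
\[
H^0K_l\xrightarrow{u}H^0K_j\xrightarrow{v}H^0K_i .
\]
Thus $\ker v$ is a summand of $H^0K_j$ and lies in $\cT$. The long exact cohomology sequence gives $\ker v\cong H^{-1}(K_i/K_j)\in\cF$. Hence $v$ is injective, and therefore bijective. So $K_j\to K_i$ is an isomorphism, a contradiction.

Now suppose we have a sequence of non-invertible epimorphisms. We may assume that the surjections $H^0K_i\to H^0K_{i+1}$ are bijective, so that all $H^{-1}K_i$ have the same length. As before, there are $i<j<l$ such that \eqref{fit} applies to
\[
H^{-1}K_i\xrightarrow{u}H^{-1}K_j\xrightarrow{v}H^{-1}K_l .
\]
The cokernel of $u$ is then a summand of $H^{-1}K_j$, so it lies in $\cF$. It is also isomorphic to $H^0(\ker(K_i\to K_j))\in\cT$. Hence $u$ is bijective and $K_i\to K_j$ is an isomorphism, a contradiction.
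\end{proof}

\subsection{Full rank implies silting}
Assume that $r=|\Lambda|$. The $[X_i]$ then span $K_0(\proj\Lambda)\otimes\mathbb Q$. If $Y\in\cW$, then $\chi(X_i,Y)=0$ for all $i$, so $\chi(P',Y)=0$ for every projective module $P'$. Therefore
\begin{equation}\label{zero}
[Y]=0\ \text{ in }K_0(\cD)\qquad\text{for all }Y\in\cW .
\end{equation}

\emph{Step 1: objects of $\cW$ have finite length in $\cH$.}
By Proposition \ref{hearts}(2), shifting by $-1$ turns short exact sequences in $\cW$ into short exact sequences in $\cB$. By \eqref{zero}, every $K\in\cW[-1]$ satisfies $\ell(H^{-1}K)=\ell(H^0K)$. Lemma \ref{chain} now gives both chain conditions.

\smallskip
\emph{Step 2: all objects of $\cH$ have finite length.}
Let $Y_0\supseteq Y_1\supseteq\cdots$ be a descending chain in $\cH$. Since $FY_0$ has finite length, we may assume that $FY_i=FY_0$ for all $i$. Let $Y'$ be the image of a map $P^m\to Y_0$ given by generators of $FY_0$. Then $Y'\subseteq Y_i$ for all $i$, and $Y_0/Y'\in\cW$. By Step 1 the chain stops.

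For ascending chains we use the Nakayama functor $\nu$. There is a natural isomorphism $\Hom(Y,\nu X)\cong(FY)^\vee$ for $Y\in\cD$, where $\vee$ is Matlis duality over $R$. In particular $\Hom(\cH[j],\nu X)=0$ for $j>0$, so $H^j_\cH(\nu X)=0$ for $j<0$. Hence $I=H^0_\cH(\nu X)$ represents the exact functor $(F-)^\vee$ on $\cH$. So $I$ is injective in $\cH$, and $\cW=\{Y\in\cH:\Hom(Y,I)=0\}$.

Let $Y_0\subseteq Y_1\subseteq\cdots\subseteq Y$ be an ascending chain. We may assume that the $FY_i$ are all equal. After factoring out $Y_0$, all $Y_i$ lie in $\cW$. Let $Y''$ be the kernel of a map $Y\to I^m$ given by generators of $\Hom(Y,I)$. It contains every $Y_i$. Any map $Y''\to I$ extends to $Y$ and is therefore zero. Thus $Y''\in\cW$, and the chain stops by Step 1.

\smallskip
\emph{Step 3: $\cW=0$.}
By Step 2, $K_0(\cD)=K_0(\cH)$ is free on the simple objects of $\cH$. So a nonzero object of $\cH$ has nonzero class. Now use \eqref{zero}.

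\smallskip
\emph{Step 4: $X$ generates.}
Proposition \ref{hearts}(1) gives $F^iY\cong F(H^i_\cH Y)$ for all $Y\in\cD$. Objects of $\cH$ have no ordinary cohomology in positive degrees. So Step 3 yields
\begin{equation}\label{aisle}
F^iY=0\text{ for all }i>0\quad\Longrightarrow\quad H^iY=0\text{ for all }i>0 .
\end{equation}
Put $Y_0=\Lambda[2]$, so that $F^{>0}Y_0=0$. Choose triangles
\[
Y_{j+1}\to X^{\oplus m_j}\to Y_j\to Y_{j+1}[1]
\]
in which $F(X^{\oplus m_j})\to FY_j$ is onto. Since $X$ is presilting, induction gives $F^{>0}Y_j=0$ for all $j$.

The composite $Y_0\to Y_1[1]\to Y_2[2]\to Y_3[3]$ has its cone in $\thick X$. It belongs to $\Hom(\Lambda[2],Y_3[3])=H^1Y_3$, which is zero by \eqref{aisle}. So the cone has $Y_0[1]$ as a summand, and $\Lambda\in\thick X$. This proves Theorem \ref{A}. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
For (1), apply Theorem \ref{A} to the minimal projective resolution of $T$.

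For (2), let $X=P_{\ge-2}(M)$. For $i>0$ we have $\Hom(X,P[2+i])=0$ and $\Hom(P[2],X[i])=\Hom(P,H^{i-2}X)=0$. So $X\oplus P[2]$ is presilting. The indecomposable summands of $X$ are the complexes $P_{\ge-2}(M')$ for the indecomposable summands $M'$ of $M$ \cite[Proposition 5.6]{MM}. Hence $|X\oplus P[2]|=|M|+|P|$, and Theorem \ref{A} applies.
\end{proof}

\section{Four terms: proof of Theorem \ref{B}}

The simple finite-dimensional $\mathfrak{sl}_2$-modules in characteristic zero have no extensions in degrees $1$ and $2$. Each has a self-extension in degree $3$. We enlarge the Chevalley--Eilenberg algebra so that all cohomology of positive degree disappears, at the price of new morphisms in degree $0$. We first explain how a dg algebra of this kind yields an ordinary algebra.

In this section all spaces are finite-dimensional over $k$, and differentials have degree $+1$.

\subsection{From dg algebras to algebras}
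Let $E=E^0\oplus E^1\oplus E^2\oplus E^3$ be a dg algebra. Let $\cM$ be the abelian category of right dg $E$-modules concentrated in degrees $0,\dots,3$. Its morphisms are the $E$-linear chain maps of degree $0$, not taken up to homotopy.

If $Z$ is a non-negatively graded dg module, then $Z^{>3}$ is a dg submodule. Put $\overline Z=Z/Z^{>3}$. The functor $Z\mapsto\overline Z$ is exact, and $\Hom(\overline Z,Y)=\Hom(Z,Y)$ for $Y\in\cM$.

For $0\le j\le3$, the exact functor $Y\mapsto Y^j$ on $\cM$ is represented by $P_j=\overline{gE\oplus(\partial g)E}$, where $g$ and $\partial g$ are free generators of degrees $j$ and $j+1$. So $P_0\oplus\dots\oplus P_3$ is a projective generator, and
\[
\cM\simeq\modu\Lambda_E,\qquad\text{where }\Lambda_E=\End(P_0\oplus\dots\oplus P_3)^{\rm op}.
\]
We have
\begin{equation}\label{dim}
\Hom(P_j,P_i)\cong E^{j-i}\oplus E^{j-i-1}.
\end{equation}
Thus $\Lambda_E^{\rm op}$ is a triangular matrix algebra with four diagonal blocks $E^0$. Consequently $|\Lambda_E|=4|E^0|$, and $\Lambda_E$ has finite global dimension if $E^0$ does.

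The next lemma is a dg version of a standard comparison for complexes, which is also used in \cite[\S2]{CT}.

\begin{lem}\label{ext}
Let $0\neq T\in\cM$, and suppose that its underlying graded module lies in $\add E$. Then $T$ has projective dimension $3$ in $\cM$. For $Y\in\cM$ and $i\ge0$,
\[
\Ext^i_\cM(T,Y)\cong H^i\Hom^\bullet_E(T,Y).
\]
The class of $T$ in $K_0(\proj\Lambda_E)$ depends only on the underlying graded module, and does so additively.
\end{lem}

\begin{proof}
For $j\ge0$ let $Z_j$ be the cone of the identity of $T[-j-1]$. There are exact sequences
\[
0\to\overline{T[-j-1]}\to\overline{Z_j}\to\overline{T[-j]}\to0 .
\]
A chain map $Z_j\to Y$ is a pair $(f,\pm\partial f)$, where $f\in\Hom^j_E(T,Y)$ is arbitrary and $\partial$ is the differential of the Hom complex. So $\overline{Z_j}$ represents the exact functor $\Hom^j_E(T,-)$. It is therefore projective, and it depends only on the graded module $T$.

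Since $\overline{T[-4]}=0$, the sequences splice to a projective resolution
\[
0\to\overline{Z_3}\to\overline{Z_2}\to\overline{Z_1}\to\overline{Z_0}\to T\to0 .
\]
Applying $\Hom(-,Y)$ gives $\Hom^\bullet_E(T,Y)$, up to the signs of the differentials. For $Y=\overline{T[-3]}$ this complex is nonzero and concentrated in degree $3$. So the projective dimension is exactly $3$.
\end{proof}

\subsection{Twisted complexes}
Let $C=k\oplus C^1\oplus C^2\oplus C^3$ be a dg algebra. A \emph{flat connection} is a vector space $V$ with an element $\alpha_V\in C^1\otimes\End_k V$ satisfying $d\alpha_V+\alpha_V^2=0$. For flat connections $V,W$ and a dg $C$-bimodule $M$, define the complex
\[
M(V,W)=M\otimes\Hom_k(V,W),\qquad Df=df+\alpha_Wf-(-1)^{|f|}f\alpha_V .
\]
Here and below, $|f|$ is the degree of a homogeneous element. The functor $M\mapsto M(V,W)$ is exact and commutes with shifts and cones.

The dual bimodule $M^*$ has the usual structure:
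\[
\begin{gathered}
(d\varphi)(m)=-(-1)^{|\varphi|}\varphi(dm),\qquad(\varphi c)(m)=\varphi(cm),\\
(c\varphi)(m)=(-1)^{|c|(|\varphi|+|m|)}\varphi(mc).
\end{gathered}
\]
The formula $\langle\varphi\otimes f,m\otimes g\rangle=\varphi(m)\tr(fg)$ defines a perfect pairing of $M^*(V,W)$ with $M(W,V)$. Cyclicity of the trace gives $\langle\alpha_Wx,y\rangle=-\langle x,y\alpha_W\rangle$ and $\langle x\alpha_V,y\rangle=\langle x,\alpha_Vy\rangle$. Hence $\langle Dx,y\rangle=-(-1)^{|x|}\langle x,Dy\rangle$, and
\begin{equation}\label{dual}
H^jM^*(V,W)\cong\bigl(H^{-j}M(W,V)\bigr)^* .
\end{equation}

Suppose we are given bilinear maps $\lambda:C^1\times C^3\to C^2$ and $\rho:C^3\times C^1\to C^2$. Extend them to matrix coefficients by composing the matrices, and put
\[
\sigma:C^3(V,W)\to C^2(V,W),\qquad\sigma(y)=\lambda(\alpha_W,y)-\rho(y,\alpha_V).
\]
Call a set $\cV$ of flat connections \emph{admissible} if, for some fixed $\lambda$ and $\rho$, the following hold for all $V,W\in\cV$.
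\begin{itemize}
\item[(H1)] $H^0C(V,V)=k\cdot1$, and $H^0C(V,W)=0$ if $V\ne W$. Also $\dim V\ne0$ in $k$.
\item[(H2)] $H^1C(V,W)=H^2C(V,W)=0$.
\item[(H3)] $D\sigma$ maps the subspace $DC^2(V,W)$ of $C^3(V,W)$ bijectively to itself.
\end{itemize}

\subsection{The enlarged dg algebra}
Fix an admissible set $\cV$. Put $B=C/C^3$. Let $\phi:B\to k\to B^*$ be the augmentation followed by its dual. This is a morphism of dg $C$-bimodules. Put
\[
Q=\cone(\phi)[-2].
\]
As a graded bimodule, $Q=B[-1]\oplus B^*[-2]$. It lies in degrees $0,\dots,3$, it is annihilated by $C^3$ on both sides, and $Q^3=C^2$.

Let $U=\{u(c):c\in C^3\}$ be a copy of $C^3$ placed in degree $2$. Define
\[
E=C\oplus U\oplus Q
\]
with the following structure.
\begin{itemize}
\item $C$ is a dg subalgebra with the same unit as $E$, and $Q$ keeps its dg bimodule structure.
\item The product of any two elements of $U\oplus Q$ is zero.
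\item For $\xi\in C^1$ put $\xi\,u(c)=\lambda(\xi,c)\in Q^3$ and $u(c)\,\xi=\rho(c,\xi)\in Q^3$. The space $C^{\ge2}$ annihilates $U$.
\item $d\,u(c)=c$.
\end{itemize}

This is a dg algebra. To see this, only identities involving an element $u\in U$ need checking, and $d^2u=0$ for degree reasons. In a triple product, if another factor lies in $U\oplus Q$, both bracketings vanish. If both other factors lie in $C^{>0}$, the product has degree at least $4$.

The Leibniz rule for $xu$ and $ux$ with $x\in C^{>0}$ is an identity in degree at least $4$. For $x\in U\oplus Q$ all its terms vanish, because $dx$ and $du$ lie in $C^3\oplus Q$, which annihilates $U\oplus Q$.

Note that $Q$ is a dg ideal of square zero and that $E^0=k\oplus Q^0$ is local.

\begin{pro}\label{vanish}
For all $V,W\in\cV$ we have $H^iE(V,W)=0$ for $i>0$, and there is an exact sequence
\[
0\to H^0Q(V,W)\to H^0E(V,W)\to H^0C(V,W)\to0 .
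\]
\end{pro}

\begin{proof}
Put $N=C^2(V,W)/DC^1(V,W)$. By (H2), the cohomology of $B(V,W)$ in degrees $0,1,2$ is $H^0C(V,W)$, $0$ and $N$.

\emph{The ideal $Q$.} By \eqref{dual}, $H^jB^*(V,W)=0$ unless $j\in\{0,-2\}$. The map
\[
H^0(\phi):H^0C(V,W)\to\bigl(H^0C(W,V)\bigr)^*
\]
is given by the trace pairing, so it is bijective by (H1). The long exact sequence of the cone gives
\[
H^1Q(V,W)=H^2Q(V,W)=0,\qquad H^3Q(V,W)\cong N .
\]
The last isomorphism is induced by $Q^3=C^2$.

\emph{The quotient $E/Q$.} The kernel of $E/Q\to B$ is $U\oplus C^3$. Its differential is an isomorphism $U\to C^3$, and $C^1$ acts on it by zero. So its twisted complex is acyclic. Hence $(E/Q)(V,W)$ has the same cohomology as $B(V,W)$.

The long exact sequence for $Q\subset E$ now gives the assertion about $H^0$, the vanishing of $H^1E(V,W)$, and an exact sequence
\[
0\to H^2E(V,W)\to N\xrightarrow{\ \delta\ }N\to H^3E(V,W)\to0 .
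\]

\emph{The connecting map.} For $y\in C^3(V,W)$, the definition of $E$ gives $D(u(y))=y+\sigma(y)$, where $\sigma(y)$ is regarded as an element of $Q^3(V,W)$. So for $z\in C^2(V,W)$,
\[
D\bigl(z-u(Dz)\bigr)=-\sigma(Dz)\in Q^3(V,W).
\]
Thus $\delta[z]=-[\sigma Dz]$. By (H2), $D$ induces an isomorphism $N\to DC^2(V,W)$. It carries $\delta$ to $-D\sigma$, which is bijective by (H3).
\end{proof}

\begin{pro}\label{modules}
Let $\cV$ be admissible. The algebra $\Lambda_E$ has four simple modules. It has pairwise non-isomorphic indecomposable modules $T_V$, for $V\in\cV$, of projective dimension three, with $\Ext^{>0}(T_V,T_W)=0$ for all $V,W$. In $K_0(\proj\Lambda_E)$, the class $[T_V]$ is $\dim V$ times a fixed class.

The same holds over an algebra of finite global dimension with eight simple modules.
\end{pro}

\begin{proof}
Since $E^0$ is local, $|\Lambda_E|=4$. Let $T_V$ be the free right $E$-module $E\otimes V$ with differential $y\mapsto dy+\alpha_Vy$. Then $T_V\in\cM$ and $\Hom^\bullet_E(T_V,T_W)=E(V,W)$. Lemma \ref{ext} and Proposition \ref{vanish} give the projective dimension, the vanishing of extensions and the statement about classes.

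We also have $\Hom(T_V,T_W)=H^0E(V,W)$. Any two morphisms coming from $Q$ compose to zero. By (H1), $\End(T_V)$ is the sum of $k\cdot 1$ and an ideal of square zero, so $T_V$ is indecomposable. If $V\ne W$, all morphisms in both directions come from $Q$, so $T_V\not\cong T_W$.

For finite global dimension we use a dg form of Auslander's construction. Put
\[
\widetilde E=\begin{pmatrix}E&Q\\E/Q&E/Q\end{pmatrix}
=\begin{pmatrix}E&Q\\E&E\end{pmatrix}\Big/\begin{pmatrix}0&0\\Q&Q\end{pmatrix}.
\]
The subspace factored out is a dg ideal because $Q\cdot Q=0$. So $\widetilde E$ is a dg algebra in degrees $0,\dots,3$.

Let $e_1,e_2$ be its diagonal idempotents, so that $e_1\widetilde Ee_1=E$. Give $\widetilde T_V=e_1\widetilde E\otimes V$ the differential $y\mapsto dy+\alpha_Vy$. Then $\Hom^\bullet(\widetilde T_V,\widetilde T_W)=E(V,W)$ again, and the preceding argument applies over $\Lambda_{\widetilde E}$.

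Finally, the algebra
\[
A=\widetilde E^0=\begin{pmatrix}k\oplus Q^0&Q^0\\k&k\end{pmatrix}
\]
has two simple right modules $S_1,S_2$. We have $\rad(e_1A)\cong(e_2A)^{\dim Q^0}$ and $\rad(e_2A)\cong S_1$. So $A$ has global dimension at most two. Hence $\Lambda_{\widetilde E}$ has finite global dimension and eight simple modules.
\end{proof}

\subsection{Two admissible sets}

\subsubsection*{An infinite set in characteristic zero}
Let $\g=\mathfrak{sl}_2(k)$, with basis $x_1,x_2,x_3$ and dual basis $\xi_1,\xi_2,\xi_3$. Let $C=\bigwedge\g^*$ be the Chevalley--Eilenberg algebra. A $\g$-module $V$ gives the flat connection $\alpha_V=\sum_i\xi_i\otimes x_i$. The complex $C(V,W)$ is the Chevalley--Eilenberg complex of the $\g$-module $H=\Hom_k(V,W)$:
\[
D(c\otimes f)=dc\otimes f+\sum_i\xi_ic\otimes x_i\cdot f .
\]
Let $\cV=\{V_1,V_2,\dots\}$, where $V_n$ is the absolutely simple module of dimension $n$. Then (H1) follows from Schur's lemma, and (H2) from Whitehead's two lemmas.

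For (H3), choose $0\ne\omega\in C^3$. Let $(\,,)$ be the form on $\g^*$ dual to the Killing form. Define $*:C^1\to C^2$ by $\xi\wedge*\xi'=(\xi,\xi')\omega$, and put $\lambda(\xi,\omega)=\rho(\omega,\xi)=*\xi$. Then
\[
\sigma(\omega\otimes f)=\sum_i*\xi_i\otimes x_i\cdot f .
\]
Since $\g$ is unimodular, $dC^2=0$. Therefore
\[
DC^2(V,W)=\omega\otimes\g H,\qquad
D\sigma(\omega\otimes f)=\omega\otimes\sum_{i,j}(\xi_j,\xi_i)\,x_j\cdot(x_i\cdot f).
\]
The last operator is the Casimir operator. It is invertible on $\g H$, which is the sum of the nontrivial simple submodules of $H$. So $\cV$ is admissible.

The graded dimensions of $C$, $U$, $B[-1]$ and $B^*[-2]$ are
\[
(1,3,3,1),\qquad(0,0,1,0),\qquad(0,1,3,3),\qquad(3,3,1,0).
\]
So $E$ has graded dimension $(4,7,8,4)$. By \eqref{dim},
\[
\dim\Lambda_E=4\cdot4+3\cdot11+2\cdot15+12=91 .
\]
The module $T_n=T_{V_n}$ has dimension vector $n(4,7,8,4)$. Taking Euler characteristics shows that $\dim\Hom(T_m,T_n)=mn$.

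\subsubsection*{Finite sets over any field}
Let $C$ be the free algebra on $\xi_1,\dots,\xi_r$, all of degree $1$, modulo the words of length $4$. Put $d\xi_i=-\xi_i^2$. Let $V_j=k$ with $\alpha_{V_j}=\xi_j$. In $C(V_l,V_j)$ we have $D1=\xi_j-\xi_l$, which gives (H1).

For a word $w$, put $h_j(\xi_iw)=\delta_{ij}w$. In $C(V_l,V_j)$,
\[
D(\xi_iw)=\xi_j\xi_iw-\xi_i\bigl(Dw+(\xi_i-\xi_j)w\bigr).
\]
Hence $h_jD+Dh_j=1$ in degrees $1$ and $2$, which gives (H2).

Take $\lambda(\xi_j,c)=h_j(c)$ and $\rho=0$. Then $\sigma=h_j$. For $z$ of degree $2$ we get $D\sigma Dz=D(z-Dh_jz)=Dz$, which gives (H3).

\smallskip
Applying Proposition \ref{modules} to these two sets proves Theorem \ref{B}. \qed

\section{Proof of Theorem \ref{C}}

We use Miyashita's symmetry theorem \cite[Theorem 1.5]{Mi}: an $n$-tilting module is also $n$-tilting over its endomorphism ring.

Both conditions in Theorem \ref{C} imply that $M$ is $\tau_n$-rigid. So assume that $X=P_{\ge-n}(M)$ is presilting. Put $\Gamma=\Lambda/\ann M$ and $S=\End_\Lambda(M)$. Consider the contravariant triangle functor
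\[
G=\Hom^\bullet_\Lambda(-,M):K^b(\proj\Lambda)\to D^b(\modu S).
\]
The cone of $X\to M$ is a module placed in degree $-n-1$. Hence:
\begin{itemize}
\item[$(*)$] If $Y\in K^b(\proj\Lambda)$ has no terms in degrees below $-n$, then $\Hom(Y,X[i])\to\Hom(Y,M[i])$ is onto for $i\ge0$.
\end{itemize}
Taking $Y=X$ shows that $GX\cong S$. Also $G\Lambda={}_SM$.

\subsection*{Sufficiency}
Suppose that $M$ is sincere and $n$-tilting over $\Gamma$. Sincerity gives $\ann M\subseteq\rad\Lambda$.

Let $Y\ne0$ be a bounded minimal complex of projectives whose lowest term is in degree $-t$. The functor $\Hom(Y,-[t])$ is right exact on $\modu\Lambda$ and nonzero on $\Lambda/\rad\Lambda$. So it is nonzero on $\Gamma$. Since $\Gamma$ has an $\add M$-coresolution of length $n$, we get $\Hom(Y,M[j])\ne0$ for some $j$ with $t-n\le j\le t$.

This has two consequences. First, $GY=0$ implies $Y=0$. Second, if $GY$ is a module in degree $0$, then $t\le n$, so $(*)$ applies to $Y$.

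We claim that $Y\in\thick X$ whenever $GY$ is an $S$-module of finite projective dimension. Choose $Y\to M'$ with $M'\in\add M$ such that $\Hom(M',M)\to GY$ is a projective cover. By $(*)$, this map lifts to $Y\to P_{\ge-n}(M')$. Let $Y'$ be the cone of the lift. Then $GY'$ is the first syzygy of $GY$. If $GY$ is projective, then $GY'=0$ and so $Y'=0$. The claim follows by induction on the projective dimension.

By Miyashita's theorem $\pd_SM\le n$. So the claim applies to $Y=\Lambda$, and $X$ is silting.

\subsection*{Necessity}
Suppose that $X$ is silting. Then $M$ is sincere \cite[Theorem 5.7]{MM}. Since $X$ is an $(n+1)$-term silting complex, there are triangles
\[
Y_i\to X_i\to Y_{i+1}\to Y_i[1]\qquad(0\le i<n)
\]
with $Y_0=\Lambda$, $Y_n=X_n$ and $X_0,\dots,X_n\in\add X$. See \cite[Proposition 3.9]{We} or the proof of \cite[Theorem 6.10(a)]{MM}.

Ascending induction gives $H^jY_i=0$ for $j>0$. Descending induction gives $H^jY_i=0$ for $-i<j<0$. Putting $M_i=H^0X_i\in\add M$, we obtain an exact sequence
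\begin{equation}\label{cores}
\Lambda\to M_0\to M_1\to\dots\to M_n\to0 .
\end{equation}

Each $GY_i$ has no cohomology in negative degrees, because $H^{>0}Y_i=0$. It has none in positive degrees, by descending induction. So $G$ turns the triangles into short exact sequences. They splice to a projective resolution of $S$-modules
\[
0\to\Hom(M_n,M)\to\dots\to\Hom(M_0,M)\to M\to0 .
\]
Applying $\Hom_S(-,M)$ to its projective terms returns the complex $M_0\to\dots\to M_n$. By \eqref{cores}, $\Ext^{>0}_S(M,M)=0$ and the natural map $\Lambda\to\End_S(M)$ is onto. Thus $\End_S(M)=\Gamma$.

Finally, write $X=(P^{-n}\to\dots\to P^0)$. The isomorphism $GX\cong S$ is an exact sequence
\[
0\to S\to\Hom(P^0,M)\to\dots\to\Hom(P^{-n},M)\to0 ,
\]
whose terms after $S$ lie in $\add{}_SM$. So ${}_SM$ is $n$-tilting. By Miyashita's theorem, $M$ is $n$-tilting over $\Gamma$.

\subsection*{The conjectures}
Conjecture 3 of \cite{MM} is the sufficiency statement for modules that are $m$-tilting over $\Gamma$ with $m\le n$. Such modules are $n$-tilting, so the conjecture holds.

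Conjectures 1 and 2 concern a $\tau_n$-tilting module $M$. They say that its $\tau_n$-perpendicular category is preenveloping, and that $M$ is $\tau_n$-rigid over $\Gamma$. By \cite[Theorem 6.21]{MM}, both hold once $M$ is $n$-tilting over $\Gamma$. \qed

\section{A remaining question}

Theorems \ref{A} and \ref{B} settle the rank and boundedness questions for each projective dimension. One case of the related completion problem is not decided here. If $T$ is pretilting, $\pd T=2$ and $|T|=|\Lambda|-1$, must $T$ be a summand of a tilting module? The answer is negative if $|\Lambda|-1$ is replaced by $|\Lambda|-2$ \cite{RS}. By Theorem \ref{B}, it is also negative in projective dimension three.

\end{document}
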